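\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\sHom}{\mathsf{Hom}}
\newcommand{\HomA}{\mathsf{Hom}_{\mathsf{A}}}
\newcommand{\flow}{\mathsf{U}\Gamma}
\newcommand{\bdry}{\partial_\infty\Gamma}
\newcommand{\Per}{\mathsf{Per}}
\newcommand{\defeq}{\mathrel{\mathop:}=}

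\title[Margulis spacetimes of closed surfaces]{Margulis spacetimes of closed surfaces:\\ existence and universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the fundamental group of a closed orientable hyperbolic surface acts properly on $\R^{2n+1}$, with linear part Anosov and Zariski dense in $\SO_0(n+1,n)$, if and only if $n$ is odd and at least three. For $n\equiv1\pmod 4$ this determines, up to finite index, all the hyperbolic groups which admit a Margulis spacetime of dimension $2n+1$. We also show that the marked Margulis invariant spectra of a free or surface group are universal: as $n$ grows they approximate the periods of every positive flip invariant function on the flow space. In particular, they approximate every word metric, and the bottom of the spectrum can be prescribed arbitrarily.
\end{abstract}

\maketitle
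\tableofcontents

\section*{Introduction}

This article is about two questions on higher dimensional Margulis spacetimes: which groups admit one, and which marked Margulis invariant spectra occur.

Milnor \cite{Mil} asked whether a non-abelian free group can act properly on an affine space. Margulis \cite{Mar} found such actions on $\R^3$, with linear part in $\SO_0(2,1)$. Abels--Margulis--Soifer \cite{AMS1,AMS2} then treated all the orthogonal groups. They proved that, for $p\geqslant q\geqslant1$, a proper action on $\R^{p+q}$ with linear part Zariski dense in $\SO(p,q)$ exists exactly when $p=q+1$ and $q$ is odd. Their groups are free, and so are those of Burelle--\v Zager Korenjak \cite{BZ}.

Let $\sH\defeq\SO_0(n+1,n)$ and $\sG\defeq\sH\ltimes\R^{2n+1}$, and let $\Gamma$ be a word hyperbolic group. An injective homomorphism $\rho=(L_\rho,u_\rho):\Gamma\to\sG$ is called a \emph{Margulis spacetime} if $\rho(\Gamma)$ acts properly and $L_\rho$ is Anosov with respect to the stabilizer of a maximal isotropic subspace. Extending the work of Goldman--Labourie--Margulis \cite{GLM}, Ghosh--Treib \cite{GT} characterized these representations by their Margulis invariants $\alpha_\rho(\gamma)$. Ghosh \cite{Gh} studied the moduli space $\sM(\Gamma,\sG)$ of those whose linear part is Zariski dense and is a smooth point of the representation variety. He constructed a pressure metric on its constant entropy sections, which he calls Margulis multiverses. This theory is written for all hyperbolic groups, under the standing assumption that $\sM(\Gamma,\sG)$ is non-empty. We know of no example in the literature in which $\Gamma$ is not virtually free.

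For closed surface groups the known results on this assumption are negative. Mess \cite{Mess} ruled out $n=1$ (see also \cite{GM}). Labourie \cite{Lab1} ruled out irreducible Fuchsian linear parts for all $n$. Danciger--Zhang \cite{DZ} and Labourie \cite{Lab2} ruled out the whole Hitchin component. Proper affine actions of surface groups do exist, by Danciger--Gu\'eritaud--Kassel \cite{DGK} and Bridgeman--Canary--Sambarino \cite{BCS}. But these are actions on Lie algebras, in which the eigenvalue one is not simple, so they are not Margulis spacetimes. We show that for surface groups the theorem of Mess is the only new obstruction:

\begin{theorem}\label{thm:exist}
Suppose $\Gamma$ is the fundamental group of a closed orientable surface of genus at least two. Then $\sM(\Gamma,\sG)$ is non-empty if and only if $n$ is odd and $n\geqslant3$.
\end{theorem}

Together with \cite{AMS1,AMS2,Mess}, this says that $\Gamma$ acts properly on $\R^{p+q}$ with linear part Zariski dense in $\SO(p,q)$, $p\geqslant q\geqslant 1$, if and only if $(p,q)$ is one of $(4,3),(6,5),(8,7),\dots$. In every second one of these signatures we can list all the groups which occur in the Anosov setting:

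\begin{theorem}\label{thm:class}
Suppose $n\equiv1\pmod 4$, $n\geqslant5$ and $\Gamma$ is a non-elementary word hyperbolic group. Then some finite index subgroup of $\Gamma$ admits a Margulis spacetime in $\sG$ if and only if $\Gamma$ is virtually free or virtually a closed surface group.
\end{theorem}

The new half of this statement is the existence. The other half is an orientation argument of the kind used by Dey--Greenberg--Riestenberg \cite{DGR} and Kineider--Troubat \cite{KT}.

We turn to the spectra. Let $\Gamma$ be a free or surface group, realized as a convex cocompact group of isometries of $\HH$. Let $\flow$ be its flow space, $\ell(\gamma)$ the length of the closed orbit of $\gamma\neq e$, and $\int_\gamma f$ the integral of $f$ along this orbit. The Margulis invariants of a Margulis spacetime are the periods $\int_\gamma f_\rho$ of a function $f_\rho$, the Labourie--Margulis invariant. Up to a global sign and a coboundary, $f_\rho$ is positive and invariant under the \emph{flip} $v\mapsto-v$. The entropy and the pressure form of \cite{Gh} are pulled back from a space of functions by $\rho\mapsto f_\rho$. We show that, once $n$ is allowed to grow, the image of this map is dense among the positive flip invariant classes.

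\begin{theorem}\label{thm:univ}
Suppose $\Gamma$ is a finitely generated non-abelian free group or a closed orientable surface group of genus at least two. Suppose $f_1,\dots,f_k:\flow\to\R$ are continuous and flip invariant, and $\epsilon>0$. Then for every large enough odd $n$ there exist a Zariski dense Anosov representation $\varrho:\Gamma\to\sH$ and $\varrho$-cocycles $u_1,\dots,u_k$ such that
\[\Big|\alpha_{(\varrho,u_i)}(\gamma)-\int_\gamma f_i\Big|\leqslant\epsilon\,\ell(\gamma)\quad\text{for all $i$ and all $\gamma\neq e$.}\]
Moreover, if $f_i>\epsilon$ then $[(\varrho,u_i)]\in\sM(\Gamma,\sG)$.
\end{theorem}

We note that a single linear part serves all the $f_i$. We record two consequences, for $\Gamma$ as in Theorem \ref{thm:univ}.

\begin{corollary}\label{cor:word}
Suppose $\|\gamma\|\defeq\lim_m|\gamma^m|/m$ is the stable word length for some finite generating set of $\Gamma$, and $\epsilon>0$. Then for every large enough odd $n$ there exists $[\rho]\in\sM(\Gamma,\sG)$ such that
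\[(1-\epsilon)\|\gamma\|\leqslant\alpha_\rho(\gamma)\leqslant(1+\epsilon)\|\gamma\|\quad\text{for all $\gamma\neq e$.}\]
\end{corollary}

\begin{corollary}\label{cor:bottom}
Suppose $\gamma_1,\dots,\gamma_k\in\Gamma$ represent distinct unoriented primitive closed geodesics and $a_1,\dots,a_k,R>0$. Then for every large enough odd $n$ there exists $[\rho]\in\sM(\Gamma,\sG)$ such that $\alpha_\rho(\gamma_i)=a_i$ for all $i$, while every other unoriented primitive closed geodesic has Margulis invariant greater than $R$.
\end{corollary}

All these Zariski dense examples are perturbations of actions whose linear part is not reductive. The Margulis invariant of a cocycle with values in a Fuchsian $\R^{2,1}$ has mean zero \cite{GM}. We extend $\R^{2,1}$ by a module $W$ which has no neutral direction. The Margulis invariant then acquires a term which is bilinear in the class of the extension and in the $W$-component of the translational part. A holomorphic form of weight three makes this term positive. Forms built from functions on the circle at infinity, and summed over deep finite index subgroups, make it as close as we please to any flip invariant function.

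Several ingredients come from earlier work. The use of holomorphic differentials to represent affine deformations is from \cite{Lab1}. Solving the flow equation in the non-neutral directions is from \cite{GLM}. That a variation of lengths can have a sign at second order, although it has none at first order, also underlies \cite{BCS}. Our formula \eqref{eq:positive} has the same shape as Wolf's formula \cite{Wolf} for the Weil--Petersson Hessian of length.

We do not classify the groups which occur when $n\equiv3\pmod4$. In particular, we do not know whether there is a Margulis spacetime whose group has virtual cohomological dimension greater than two. Our quotients are non-compact, and the Auslander conjecture is not addressed.

\section{Preliminaries}

In this section we fix the notation and state the known results which we use. Unless we say otherwise, $\Sigma=\Gamma\backslash\HH$ is a closed orientable hyperbolic surface of genus $g$, and $\Gamma$ is lifted to $\SL(2,\R)$. The flow space $\flow$ is the unit tangent bundle $\sU\Sigma$, and $\phi_s$ is the geodesic flow. For a convex cocompact free group, $\flow$ is the non-wandering set of the geodesic flow.

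\subsection{Margulis spacetimes}

In this subsection we recall the properness criterion. Let $\langle\,\mid\,\rangle$ be the form of signature $(n+1,n)$ preserved by $\sH$. Throughout, \emph{Anosov} refers to the stabilizer of a maximal isotropic subspace. For such a representation the flat bundle over $\flow$ is the sum of a uniformly contracted isotropic subbundle of rank $n$, a uniformly dilated one, and a line bundle orthogonal to both. An orientation convention selects a continuous flow invariant unit section $\nu_\rho$ of this line bundle. Let $\nu_\rho(\gamma)$ be its value along the axis of $\gamma$. The \emph{Margulis invariant}
\[\alpha_\rho(\gamma)\defeq\langle\rho(\gamma)p-p\mid\nu_\rho(\gamma)\rangle\]
does not depend on $p\in\R^{2n+1}$. It is linear in $u_\rho$, and $\alpha_\rho(\gamma^{-1})=(-1)^{n+1}\alpha_\rho(\gamma)$ \cite{AMS1}.

We write $\HomA(\Gamma,\sH)$ for the set of Zariski dense Anosov representations. For free and surface groups these are smooth points of the representation variety \cite{Gol}. The following statement holds for both kinds of groups.

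\begin{proposition}[\cite{GLM,GT,GW}]\label{prop:crit}
Suppose $\rho:\Gamma\to\sG$ has Anosov linear part. Then the following holds:
\begin{enumerate}
\item $\rho$ is a Margulis spacetime if and only if $\inf\alpha_\rho/\ell>0$ or $\sup\alpha_\rho/\ell<0$,
\item if $\rho_k\to\rho$, then $L_{\rho_k}$ is Anosov for large $k$ and $\sup|\alpha_{\rho_k}-\alpha_\rho|/\ell\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
A fixed partition of unity gives a section $\sigma_\rho$ of the flat affine bundle. Let $\nabla$ be the flat derivative along the flow and put $f_\rho\defeq\langle\nabla\sigma_\rho\mid\nu_\rho\rangle$. Then $\int_\gamma f_\rho=\alpha_\rho(\gamma)$ (see \cite{GT} or \cite[Section 1.5]{Gh}).

By \cite{GT}, $\rho$ is a Margulis spacetime if and only if $f_\rho$ is Liv\v sic cohomologous to a positive or to a negative function. This implies the condition in (1). Conversely, suppose $\alpha_\rho\geqslant c\ell$ with $c>0$. Periodic measures are dense among invariant probability measures \cite{Sig}, so $f_\rho$ has integral at least $c$ for all of them. Hence its averages over long enough orbit segments are positive, and they are cohomologous to $f_\rho$. The negative case is the same.

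The Anosov property is open and the limit maps vary continuously \cite[Theorem 5.13]{GW}. Hence $f_{\rho_k}\to f_\rho$ uniformly, and (2) follows.
\end{proof}

\subsection{Two Fuchsian modules}\label{ss:modules}

In this subsection we set up the coordinates used in our computations. Let $\HH=\{z=x+iy\mid y>0\}$. Let $\sS$ and $\sQ$ be the spaces of real polynomials in $t$ of degree at most $m=1$ and $m=2$ respectively. An element $h=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL(2,\R)$ acts by $(h^{-1}p)(t)=(ct+d)^mp(ht)$. The product $\sS\times\sS\to\sQ$ is equivariant. The discriminant is an invariant form of signature $(2,1)$ on $\sQ$. The norms $|p|_z\defeq|p(z)|/\sqrt y$ on $\sS$ form an equivariant family.

Let $v_0$ be the upward unit vector at $i$. For $v=hv_0$ we put $e_1(v)\defeq h\cdot1$ and $e_2(v)\defeq h\cdot t$. This is an orthonormal frame of $\sS$ at the foot of $v$, well defined up to a common sign, and
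\begin{equation}\label{eq:frame}
e_1(\phi_sv)=e^{s/2}e_1(v),\qquad e_2(\phi_sv)=e^{-s/2}e_2(v).
\end{equation}
For $Y\in\sQ$, let $\nu_v(Y)$ be the coefficient of $e_1e_2$ in the basis $(e_1^2,e_1e_2,e_2^2)$. It is the scalar product of $Y$ with the unit neutral vector $e_1e_2$, and it depends only on the oriented geodesic of $v$. If this geodesic goes from $\xi\in\R$ to $\eta\in\R$, then $e_1$ vanishes at $\eta$, $e_2$ vanishes at $\xi$, and $e_1e_2=(t-\xi)(t-\eta)/(\xi-\eta)$. Hence for $p,p'\in\sS$,
\begin{equation}\label{eq:nu}
\nu_v(pp')=\frac{p(\xi)p'(\eta)+p(\eta)p'(\xi)}{\eta-\xi}.
\end{equation}

\subsection{Cohomology of surface groups}\label{ss:cohom}

In this subsection we collect the facts which make our obstructions vanish. Let $E$ be a finite dimensional real $\Gamma$-module. We identify forms on $\Sigma$ with values in the flat bundle of $E$ with equivariant $E$-valued forms on $\HH$.

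By Poincar\'e duality, $\sH^2(\Gamma,E)$ is the largest trivial quotient of $E$. The Euler characteristic gives $\dim\sH^1(\Gamma,E)\geqslant(2g-2)\dim E$. Suppose $\sH^2(\Gamma,E)=0$. Then we have the following:
\begin{enumerate}
\item The Hodge Laplacian on $2$-forms is invertible, so $D\defeq d^*(dd^*)^{-1}$ is a right inverse of $d:\Omega^1(\Sigma,E)\to\Omega^2(\Sigma,E)$. By elliptic regularity $D$ is bounded for the supremum norms.
\item The operator $D$ is also defined for nearby flat connections $d'$, and depends continuously on them. If $\omega$ is a closed $1$-form, then $\omega-D'd'\omega$ is $d'$-closed and tends to $\omega$ as $d'\to d$.
\item The space of cocycles is the kernel of a surjective linear map $E^{2g}\to E$. Hence every cocycle extends continuously to the nearby module structures on $E$.
\end{enumerate}

We also use two facts on representation varieties. If no non-zero element of the Lie algebra of $\sH$ commutes with $L:\Gamma\to\sH$, then $L$ is a smooth point of $\sHom(\Gamma,\sH)$ and of its complexification \cite{Gol}. For a connected complex semisimple group, the connected components of the representation variety are irreducible, and they are distinguished by the obstruction to lifting to the universal cover \cite{Li}.

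\section{Triangular actions and their perturbations}

In this section we introduce a class of affine actions whose Margulis invariants are given by an explicit formula. We then show that each of them can be approximated by representations in $\sG$ with Zariski dense Anosov linear part.

\subsection{Triangular data}

In this subsection we define the actions and compute their invariants.

\begin{definition}
A module $W=\bigoplus_jW_j$ is \emph{admissible} if the flat bundle of $W_j$ is that of $\sS\otimes\pi_j$ with the connection changed to $d+\theta_j$. Here $\pi_j$ is an irreducible orthogonal representation with finite image, and $\theta_j$ is a closed real $1$-form on $\Sigma$ with $\sup|\theta_j|<1/2$. We call $W$ \emph{untwisted} if all the $\theta_j$ vanish.
\end{definition}

The kernel of $\pi_j$ is Zariski dense in $\SL(2,\R)$, so $W_j$ is irreducible. Moreover, $\dim W$ is even and $\Gamma$ acts on $W$ with positive determinant.

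Write a section of $W$ over $\sU\HH$ as $w=e_1\otimes w_1+e_2\otimes w_2$. By \eqref{eq:frame}, on the summand $W_j$ the equation $\nabla w=\varphi$ reads
\begin{equation}\label{eq:ode}
\dot w_1+\big(\tfrac12+\theta_j(v)\big)w_1=\varphi_1,\qquad\dot w_2-\big(\tfrac12-\theta_j(v)\big)w_2=\varphi_2.
\end{equation}
Hence $W$ is the sum of a uniformly contracted and a uniformly dilated subbundle, of equal rank. For bounded $\varphi$ there is exactly one bounded solution along each geodesic. In the untwisted case it is
\begin{equation}\label{eq:green}
w_1(v)=\int_{-\infty}^0e^{s/2}\varphi_1(\phi_sv)\,ds,\qquad w_2(v)=-\int_0^\infty e^{-s/2}\varphi_2(\phi_sv)\,ds.
\end{equation}
In general the integrands are multiplied by $\exp\int_0^s\theta_j(\phi_rv)\,dr$. So the solution depends continuously on $\varphi$ and on the $\theta_j$, for the supremum norms.

\begin{definition}
A \emph{triangular datum} $(W,q,\omega,\beta)$ consists of an admissible module $W$ and smooth equivariant $1$-forms $q$, $\omega$, $\beta$, with values in $\sHom(W,\sQ)$, $W$, $\sQ$ respectively, such that
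\[dq=0,\qquad d\omega=0,\qquad d\beta=q\wedge\omega.\]
Its \emph{potential} is the continuous function $f:\sU\Sigma\to\R$ given by
\[f(v)\defeq\nu_v\big(q(v)w(v)+\beta(v)\big),\]
where $w$ is the bounded solution of $\nabla w(v)=\omega(v)$.
\end{definition}

As $\sH^2(\Gamma,\sQ)=0$, any two closed forms $q,\omega$ are part of a triangular datum. We associate with a datum the space
\[\mathbb A\defeq\{(X,Y):\HH\to W\oplus\sQ\mid dX=\omega,\ dY=qX+\beta\}.\]
The form $qX+\beta$ is closed whenever $dX=\omega$. So $\mathbb A$ is an affine space of dimension $\dim W+3$, and $\Gamma$ acts affinely on it by $(\gamma Z)(z)=\gamma Z(\gamma^{-1}z)$. The linear part depends only on $(W,q)$. It is an extension
\[0\to\sQ\to E\to W\to0\]
whose class is $\pm[q]\in\sH^1(\Gamma,\sHom(W,\sQ))$.

\begin{lemma}\label{lem:period}
Suppose $\gamma\neq e$ and $v$ is a unit vector along its oriented axis. Then there exists $Z\in\mathbb A$ such that $\gamma Z-Z\in\sQ$ and $\nu_v(\gamma Z-Z)=-\int_\gamma f$.
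\end{lemma}

\begin{proof}
Let $X$ be the primitive of $\omega$ which agrees with $w$ along the axis. Then $\gamma X$ is also a primitive which is bounded along the axis, so $\gamma X=X$. Take any $Z=(X,Y)\in\mathbb A$. Then $\gamma Z-Z$ is the constant $\gamma Y-Y\in\sQ$. Let $z$ be the foot of $v$. We evaluate this constant at $\gamma z$ and use $\nu_v\circ\gamma=\nu_v$ to obtain
\[\nu_v(\gamma Y-Y)=\nu_v\big(Y(z)-Y(\gamma z)\big)=-\int_z^{\gamma z}\nu_v(qX+\beta)=-\int_\gamma f.\qedhere\]
\end{proof}

\subsection{Passing to Zariski dense orthogonal linear parts}

In this subsection we prove the approximation result on which the rest of the article rests.

\begin{proposition}\label{prop:transfer}
Suppose $(W,q,\omega_i,\beta_i)$, $1\leqslant i\leqslant k$, are triangular data with the same $q$ and the same untwisted module $W\neq0$. Let $f_i$ be their potentials, let $n=\dim W+1$ and let $\epsilon>0$. Then there exist $\varrho\in\HomA(\Gamma,\sH)$ and $\varrho$-cocycles $u_i$ such that
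\[\Big|\alpha_{(\varrho,u_i)}(\gamma)-\int_\gamma f_i\Big|\leqslant\epsilon\,\ell(\gamma)\quad\text{for all $i$ and all $\gamma\neq e$.}\]
\end{proposition}

\begin{proof}
We proceed in five steps.

(1) \emph{Twisting.} On a finite index subgroup of $\Gamma$, the modules $W$ and $\sHom(W,\sQ)$ are sums of copies of $\sS$ and $\mathsf{Sym}^3\sS$. So they have no trivial quotient, and their $\sH^2$ vanishes. We fix a closed non-exact $1$-form $\theta$ and twist $W_j$ by $t_j\theta$, where the $t_j$ are small, positive and pairwise distinct.

By Subsection \ref{ss:cohom} the twisted bundles carry closed forms $q',\omega_i'$ close to $q,\omega_i$. As $\sH^1(\Gamma,\sHom(W_j,\sQ))\neq0$, we can add a small closed form to $q'$ so that none of its components $q'_j$ is exact. We put $\beta_i'\defeq\beta_i+D(q'\wedge\omega_i'-q\wedge\omega_i)$. The new potentials are uniformly as close to the old ones as we wish. So it is enough to treat the new data, and we drop the primes.

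Let $\chi\neq1$ be the positive character defined by $d+\theta$. To an irreducible module we attach the character $|\det|^{1/\dim}$. It equals $\chi^{t_j}$ for $W_j$, $\chi^{-t_j}$ for $W_j^*$ and $1$ for $\sQ$. Hence these modules are non-trivial and pairwise non-isomorphic. Every composition factor of $\sS\otimes\pi_j\otimes\sS\otimes\pi_l$ has $|\det|=1$, since on a finite index subgroup it is the restriction of a representation of $\SL(2,\R)$. So the composition factors of $W_j^*\otimes W_l^*$ have character $\chi^{-t_j-t_l}\neq1$. It follows that
\begin{equation}\label{eq:vanish}
\sH^2(\Gamma,\wedge^2W^*)=0,\qquad\sH^2(\Gamma,W^*)=0.
\end{equation}

(2) \emph{Orthogonal extension.} We equip $V\defeq W^*\oplus\sQ\oplus W$ with the discriminant on $\sQ$ and the duality pairing on $W^*\oplus W$. The signature is $(n+1,n)$. The identity component of the stabilizer of $W^*$ in $\sH$ acts on $V/W^*=\sQ\oplus W$ through a surjection onto
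\[\big(\SO_0(\sQ)\times\mathsf{GL}^+(W)\big)\ltimes\sHom(W,\sQ),\]
with abelian kernel $\wedge^2W^*$. After a linear splitting is chosen, $E$ is a representation into this last group. The obstruction to lifting it lies in $\sH^2(\Gamma,\wedge^2W^*)$. By \eqref{eq:vanish} we obtain $L:\Gamma\to\sH$ with $V/W^*=E$.

Again by \eqref{eq:vanish}, the $E$-valued cocycle of the action on $\mathbb A_i$ lifts to a $V$-valued cocycle. So we get representations $\rho_i:\Gamma\to\sG$ with linear part $L$, and equivariant affine surjections $V\to\mathbb A_i$.

The semisimplification of $L$ is $W^*\oplus\sQ\oplus W$. By \eqref{eq:frame} and \eqref{eq:ode} its flat bundle has contracted and dilated subbundles of rank $\dim W+1=n$, so it is Anosov. A representation is Anosov if its semisimplification is \cite{GGKW}. Hence $L$ is Anosov.

(3) \emph{Margulis invariants.} The vector $\nu_{\rho_i}(\gamma)$ is fixed by $L(\gamma)$, and $\gamma$ has no eigenvalue $1$ on $W$. So it lies in $W^*\oplus\sQ=(W^*)^\perp$, and its image in $\sQ$ is the unit fixed vector $\pm e_1e_2$. Periodic orbits are dense in the connected space $\sU\Sigma$ and both neutral sections are continuous, so the sign does not depend on $\gamma$. Thus $\langle\,\cdot\mid\nu_{\rho_i}(\gamma)\rangle$ descends to $E$ and restricts to $\pm\nu_v$ on $\sQ$. We compute the Margulis invariant at a lift of the point $Z$ of Lemma \ref{lem:period}. After changing the sign of the cocycles if necessary, we get
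\[\alpha_{\rho_i}(\gamma)=\int_\gamma f_i.\]

(4) \emph{$L$ is a smooth point.} Suppose $A\in\mathfrak{so}(V)$ commutes with $L$. The composition factors of $V$ are pairwise non-isomorphic, so $A$ preserves every submodule. On $\sQ$ it induces a skew-symmetric scalar, which is zero. On $W$ it induces $\bigoplus_jA_j$, where each $A_j$ is zero or invertible. Compatibility with the extension $E$ gives $[q_j]\circ A_j=0$. As $[q_j]\neq0$, we get $A_j=0$. By skew-symmetry $A$ also vanishes on $W^*$. There is no non-zero module map $W\to\sQ$, $\sQ\to W^*$ or $W\to W^*$, so $A=0$. By Subsection \ref{ss:cohom}, $L$ is a smooth point.

(5) \emph{Zariski density.} The representation $L$ can be deformed to its semisimplification, and then to the untwisted one. The latter factors through the simply connected group $\SL(2,\C)\times\SL(W\otimes\C)$. So $L$ lies in the component $\mathcal R$ of $\sHom(\Gamma,\SO(2n+1,\C))$ formed by the representations which lift to the spin group. By \cite{Li}, $\mathcal R$ is irreducible.

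The component $\mathcal R$ contains every representation which factors through a free quotient of $\Gamma$, and some of these are Zariski dense. Hence the representations which act irreducibly on $\mathfrak{so}(2n+1,\C)$ form a non-empty Zariski open subset of $\mathcal R$. As $L$ is a smooth real point, each of its neighborhoods in $\sHom(\Gamma,\sH)$ is Zariski dense in $\mathcal R$. So we find such a representation $\varrho:\Gamma\to\sH$ arbitrarily close to $L$. It is Anosov, and therefore has infinite image. The Lie algebra of its Zariski closure is non-zero and invariant, so $\varrho$ is Zariski dense.

Finally, $V$ has no trivial composition factor, so $\sH^2(\Gamma,V)=0$. By Subsection \ref{ss:cohom} there are $\varrho$-cocycles $u_i$ with $(\varrho,u_i)\to\rho_i$ as $\varrho\to L$. We conclude by Proposition \ref{prop:crit} (2).
\end{proof}

\section{Existence and classification}

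In this section we prove Theorems \ref{thm:exist} and \ref{thm:class}.

\subsection{A positive potential}

In this subsection we show that the smallest admissible module already carries a datum with positive periods.

\begin{proposition}\label{prop:positive}
There exist $c>0$ and a triangular datum with $W=\sS$ whose potential satisfies $\int_\gamma f\geqslant c\,\ell(\gamma)$ for all $\gamma\neq e$.
\end{proposition}

\begin{proof}
By Riemann--Roch, the holomorphic automorphic forms of weight three for $\Gamma$ form a space of dimension $2g-2>0$. Let $\psi$ be a non-zero one. Then $\Omega\defeq\psi(z)(t-z)\,dz$ is a closed equivariant $1$-form with values in $\sS\otimes\C$. We put
\[\omega\defeq\mathrm{Re}\,\Omega,\qquad q(v)p\defeq\big(\mathrm{Im}\,\Omega(v)\big)\,p\quad\text{for }p\in\sS.\]
We have $\Omega(v_0)=\psi(i)(1+it)$, and the line $\C(t-z)$ depends $\SL(2,\R)$-equivariantly on $z$. Hence $\Omega(v)=\lambda(v)(e_1+ie_2)$ for all $v$, where $|\lambda|^2=y^3|\psi|^2$ is a function on $\Sigma$. So if $\omega(v)=\varphi_1e_1+\varphi_2e_2$, then $\mathrm{Im}\,\Omega(v)=-\varphi_2e_1+\varphi_1e_2$. Using \eqref{eq:ode} we obtain
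\begin{equation}\label{eq:first}
\nu_v\big(q(v)w(v)\big)=\varphi_1w_1-\varphi_2w_2=\tfrac12(w_1^2+w_2^2)+\tfrac12\tfrac{d}{ds}(w_1^2-w_2^2).
\end{equation}

It remains to choose $\beta$. Let $N:\HH\to\sQ$ be the equivariant map
\[N(z)\defeq\frac{(t-x)^2+y^2}{y}=e_1^2+e_2^2.\]
Let $dA$ be the area form. As $\Omega(iv)=i\Omega(v)$, we have
\[(q\wedge\omega)(v,iv)=-\big(\mathrm{Im}\,\Omega(v)\big)^2-\big(\mathrm{Re}\,\Omega(v)\big)^2=-|\lambda|^2N,\]
that is, $q\wedge\omega=-|\lambda|^2N\,dA$.

Let $\Delta\defeq y^2(\partial_x^2+\partial_y^2)$, and for a function $h$ put $d^ch(v)\defeq dh(iv)$. Then $dd^ch=-\Delta h\,dA$, the expression $dh\wedge d^ch'$ is symmetric in $h$ and $h'$, and $\Delta N=2N$. Let $h:\Sigma\to\R$ be the solution of
\[(2-\Delta)h=|\lambda|^2.\]
By the strong maximum principle $h>0$. We put $\beta\defeq h\,d^cN-N\,d^ch$ and compute
\[d\beta=(\Delta h-2h)N\,dA=q\wedge\omega.\]
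Moreover, $\nu_v(N)=0$, and $d^cN(v_0)=-\partial_xN(i)=2t$ gives $\nu_v(d^cN(v))=2$ for all $v$. Hence $\nu_v(\beta(v))=2h$. Together with \eqref{eq:first} this gives
\begin{equation}\label{eq:positive}
\int_\gamma f=\int_\gamma\Big(2h+\tfrac12|w|^2\Big)\geqslant2(\min h)\,\ell(\gamma),
\end{equation}
and our result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Suppose $n=2m+1$ with $m\geqslant1$. We add to the datum of Proposition \ref{prop:positive} a further $m-1$ copies of $\sS$, on which $q$ and $\omega$ vanish. This does not change the potential, and now $\dim W+1=n$. Proposition \ref{prop:transfer} with $\epsilon=c/2$ gives $\rho$ such that $L_\rho\in\HomA(\Gamma,\sH)$ and $\alpha_\rho\geqslant c\ell/2$. By Proposition \ref{prop:crit} (1), $[\rho]\in\sM(\Gamma,\sG)$.

If $n$ is even, then $\alpha_\rho(\gamma^{-1})=-\alpha_\rho(\gamma)$ and Proposition \ref{prop:crit} (1) shows that $\sM(\Gamma,\sG)$ is empty. For $n=1$, Mess \cite{Mess} proved that $\Gamma$ has no proper isometric action on $\R^{2,1}$.
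\end{proof}

\subsection{The groups which occur}

In this subsection $\Gamma$ is an arbitrary non-elementary word hyperbolic group.

\begin{proof}[Proof of Theorem \ref{thm:class}]
Surface groups admit Margulis spacetimes by Theorem \ref{thm:exist}. So do their finitely generated free subgroups, which are quasiconvex and have arbitrary rank.

Conversely, we may suppose that $\Gamma$ itself admits a Margulis spacetime and is not virtually free. The limit map assigns continuously to each $\xi\in\bdry$ an isotropic $n$-plane $P(\xi)$, and $P(\xi)\cap P(\eta)=0$ for $\xi\neq\eta$. We embed $\R^{n+1,n}$ in $\R^{n+1,n+1}$ and fix one of the two families of isotropic $(n+1)$-planes. Exactly one plane $\widehat P(\xi)$ of this family contains $P(\xi)$. For $\xi\neq\eta$, the space $\widehat P(\xi)\cap\widehat P(\eta)$ meets the hyperplane $\R^{n+1,n}$ trivially, so it has dimension at most one. Its dimension has the parity of $n+1$, because both planes lie in the same family. Hence it is zero.

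By Bonk--Kleiner \cite{BK}, $\bdry$ contains a topological circle $C$. Suppose there exists $\zeta\in\bdry\setminus C$. The isotropic $(n+1)$-planes transverse to $\widehat P(\zeta)$ are parametrized by the skew-symmetric matrices of size $n+1$. So we obtain a continuous family of such matrices $A(\xi)$, $\xi\in C$, whose differences are invertible. The Pfaffian of $A(\xi)-A(\eta)$ then has constant sign on the connected space of pairs of distinct points of $C$. But the Pfaffian has odd degree $(n+1)/2$, so it changes sign when $\xi$ and $\eta$ are exchanged. This is a contradiction. Hence $\bdry$ is a circle, and $\Gamma$ is virtually a closed surface group by \cite{Tuk,Gab,CJ}.
\end{proof}

\section{Universality of the spectra}

In this section we prove Theorem \ref{thm:univ} and its corollaries. In the first two subsections $\Gamma$ is again a closed surface group.

\subsection{Forms attached to functions on the boundary}

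In this subsection we compute the bilinear term of the potential for two forms on $\HH$ which are not equivariant.

We fix a smooth function $\tau$ with $\tau(y)=1$ for $y\leqslant1$ and $\tau(y)=0$ for $y\geqslant2$. For $F\in C_c^\infty(\R)$ let $J_xF\defeq F(x)+F'(x)(t-x)\in\sS$ be its Taylor polynomial at $x$. We define
\[X_F(z)\defeq\tau(y)J_xF,\qquad\omega_F\defeq dX_F.\]
For $y\leqslant1$ we have $\omega_F=F''(x)(t-x)\,dx$. Since $|t-x|_z=\sqrt y$ and $|dx|=y$, and since $x$ and $y$ are bounded on the support, we obtain
\begin{equation}\label{eq:decay}
|\omega_F|\leqslant C_F\,\mu,\quad\text{where }\mu(z)\defeq e^{-\frac32d(z,i)}.
\end{equation}
Applying $y\partial_x$ and $y\partial_y$ gives the same bound for each covariant derivative. Let $w_F$ be the bounded solution of $\nabla w_F(v)=\omega_F(v)$ on $\sU\HH$. By \eqref{eq:green},
\begin{equation}\label{eq:decay2}
|w_F|\leqslant C_F\,\tilde\mu,\quad\text{where }\tilde\mu(v)\defeq\int_\R e^{-|s|/2}\mu(\phi_sv)\,ds.
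\end{equation}
A ball of radius $r$ contains $O(e^r)$ points of a $\Gamma$-orbit. So $\sum_\gamma\mu\circ\gamma$ converges locally uniformly to a bounded continuous function. It follows that $\sum_\gamma\tilde\mu\circ\gamma$ is continuous too, and by Dini's theorem it converges locally uniformly.

Let $\mathcal G$ be the space of oriented geodesics $(\xi,\eta)$ of $\HH$.

\begin{lemma}\label{lem:kernel}
Suppose $F,G\in C_c^\infty(\R)$ have disjoint supports, and let
\[\varphi_{F,G}(v)\defeq\nu_v\big(\omega_G(v)\,w_F(v)\big).\]
Then the integral of $\varphi_{F,G}$ along $(\xi,\eta)\in\mathcal G$ is
\[\kappa_{F,G}(\xi,\eta)\defeq\frac{F(\xi)G(\eta)-F(\eta)G(\xi)}{\xi-\eta},\]
which is understood to be zero if $\xi$ or $\eta$ is $\infty$.
\end{lemma}

\begin{proof}
Suppose $\xi,\eta\in\R$, and let $p\in\sS$ agree with $F$ at $\xi$ and at $\eta$. Near both ends of the geodesic, the polynomial $X_F(z)-p$ takes a value $O(y)$ at $t=z$, so its norm is $O(\sqrt y)$. Hence $w_F=X_F-p$ along the geodesic. As the supports are disjoint, $\omega_GX_F=0$. So the integral is
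\[-\nu_v\Big(p\int_\xi^\eta\omega_G\Big)=-\nu_v\big(p\,(J_\eta G-J_\xi G)\big).\]
We have $F(\xi)J_\xi G=0$ and $F(\eta)J_\eta G=0$. Now \eqref{eq:nu} gives the formula.

If the end points are $x\in\R$ and $\infty$, the same argument applies with the constant polynomial $p=F(x)$. It gives $\pm\nu_v(F(x)J_xG)=0$.
\end{proof}

\subsection{Folding onto finite covers}

In this subsection we turn these forms into triangular data. All the periods below are homogeneous under positive powers, so we only consider primitive $\gamma$. For $\kappa\in C_c(\mathcal G)$, let $\Per_\kappa(\gamma)$ be the sum of $\kappa$ over the $\Gamma$-orbit of the oriented axis of $\gamma$. We use two properties of this sum.

Firstly, let $\varphi$ be a continuous function on $\sU\HH$ such that $\sum_\delta|\varphi|\circ\delta$ converges locally uniformly. If its integrals along geodesics are given by $\kappa$, then by unfolding
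\begin{equation}\label{eq:unfold}
\int_\gamma\sum_{\delta\in\Gamma}\varphi\circ\delta=\Per_\kappa(\gamma).
\end{equation}
Secondly, the geodesics of a compact set $\mathcal K\subset\mathcal G$ all meet some fixed ball in segments of length at least one, and this ball projects to $\Sigma$ with bounded multiplicity. So for $\kappa$ supported in $\mathcal K$,
\begin{equation}\label{eq:perbound}
|\Per_\kappa(\gamma)|\leqslant C_{\mathcal K}\sup|\kappa|\,\ell(\gamma).
\end{equation}

\begin{lemma}\label{lem:fold}
Suppose $F,G\in C_c^\infty(\R)$ have disjoint supports and $\epsilon>0$. Then there exists an untwisted triangular datum whose potential satisfies
\[\Big|\int_\gamma f-\Per_{\kappa_{F,G}}(\gamma)\Big|\leqslant\epsilon\,\ell(\gamma)\quad\text{for all primitive $\gamma$.}\]
\end{lemma}

\begin{proof}
Let $\Gamma_m$ be a decreasing sequence of normal subgroups of finite index with trivial intersection. Let $W^{(m)}\defeq\sS\otimes\R[\Gamma/\Gamma_m]$, and write $[\delta]$ for the basis vector of the coset $\delta\Gamma_m$. We define
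\[\omega_m\defeq\sum_{\delta\in\Gamma}(\delta\omega_F)\otimes[\delta],\qquad q_m\big(p\otimes[\delta]\big)\defeq\sum_{\delta'\in\delta\Gamma_m}(\delta'\omega_G)\,p.\]
By \eqref{eq:decay} these are smooth, closed and equivariant. We put $\beta_m\defeq D(q_m\wedge\omega_m)$. Here $D$ is the operator attached to the fixed module $\sQ$, so it does not depend on $m$. The bounded solution is $w_m=\sum_\delta(\delta w_F)\otimes[\delta]$. Hence
\begin{align*}
q_m\wedge\omega_m&=\sum_{\delta'\Gamma_m=\delta\Gamma_m}(\delta'\omega_G)\wedge(\delta\omega_F),\\
\nu_v\big(q_m(v)w_m(v)\big)&=\sum_{\delta'\Gamma_m=\delta\Gamma_m}\nu_v\big((\delta'\omega_G)(v)\,(\delta w_F)(v)\big).
\end{align*}
By \eqref{eq:decay} and \eqref{eq:decay2}, the corresponding sums over all of $\Gamma\times\Gamma$ converge absolutely and uniformly on a compact fundamental domain. Each pair with $\delta\neq\delta'$ occurs for only finitely many $m$. So both sums converge uniformly to their diagonal parts as $m\to\infty$.

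The diagonal part of the first sum vanishes, because $\omega_F$ and $\omega_G$ have disjoint supports. Hence $\beta_m\to0$ uniformly. The diagonal part of the second sum is $\sum_\delta\varphi_{F,G}\circ\delta$. So the potentials converge uniformly to this function, and we conclude by Lemma \ref{lem:kernel} and \eqref{eq:unfold}.
\end{proof}

\begin{proposition}\label{prop:dense}
Suppose $f:\sU\Sigma\to\R$ is continuous and flip invariant, and $\epsilon>0$. Then there exists a finite linear combination $f'$ of potentials of untwisted triangular data such that $|\int_\gamma(f-f')|\leqslant\epsilon\,\ell(\gamma)$ for all $\gamma\neq e$.
\end{proposition}

\begin{proof}
Using a partition of unity on $\HH$, we write $f=\sum_\delta\varphi\circ\delta$ with $\varphi$ continuous, compactly supported and flip invariant. By \eqref{eq:unfold}, $\int_\gamma f=\Per_\kappa(\gamma)$ for some $\kappa\in C_c(\mathcal G)$ with $\kappa(\xi,\eta)=\kappa(\eta,\xi)$.

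Translating $\kappa$ by an element of $\Gamma$ does not change $\Per_\kappa$, and every geodesic has a translate with finite end points. So after a symmetric partition of unity on $\mathcal G$, we may suppose that $\kappa$ is supported in $(I\times I')\cup(I'\times I)$. Here $I,I'\subset\R$ are bounded open intervals with disjoint closures.

On $I\times I'$, the function $(\xi-\eta)\kappa(\xi,\eta)$ is a uniform limit of finite sums $\sum_jF_j(\xi)G_j(\eta)$ with $F_j\in C_c^\infty(I)$ and $G_j\in C_c^\infty(I')$. The functions $\kappa_{F_j,G_j}$ are symmetric. Hence $\kappa$ is a uniform limit of sums $\sum_j\kappa_{F_j,G_j}$, all supported in one compact set. The result follows from \eqref{eq:perbound} and Lemma \ref{lem:fold}.
\end{proof}

\subsection{Spectra of Margulis spacetimes}

In this subsection we complete the proofs of the remaining results of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:univ}]
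Suppose first that $\Gamma$ is a surface group. By Proposition \ref{prop:dense} there are finitely many untwisted data $(W^j,q^j,\omega^j,\beta^j)$, with potentials $f^j$, and real numbers $c_{ij}$ such that
\[\Big|\int_\gamma\Big(f_i-\sum_jc_{ij}f^j\Big)\Big|\leqslant\frac\epsilon2\,\ell(\gamma).\]
We put $W\defeq\bigoplus_jW^j$, $q\defeq\sum_jq^j$, $\omega_i\defeq\bigoplus_jc_{ij}\omega^j$ and $\beta_i\defeq\sum_jc_{ij}\beta^j$. Then $(W,q,\omega_i,\beta_i)$ is a triangular datum with potential $\sum_jc_{ij}f^j$. By adding copies of $\sS$ on which the forms vanish, we can make $\dim W+1$ equal to any large odd number. Now we apply Proposition \ref{prop:transfer} with $\epsilon/2$.

Suppose now that $\Gamma$ is free. Its convex core is a compact hyperbolic surface with geodesic boundary. We glue a one-holed torus to each boundary component and obtain a closed hyperbolic surface $\Sigma$. Then $\flow$ is a closed flip invariant subset of $\sU\Sigma$. We extend the $f_i$ to flip invariant continuous functions on $\sU\Sigma$, apply the first case with $\epsilon/2$, and restrict to $\Gamma$. The restricted linear part is Anosov, since $\Gamma$ is quasiconvex. As $\Gamma$ is free, we can make it Zariski dense by an arbitrarily small change of the linear parts of the generators, keeping their translational parts. Proposition \ref{prop:crit} (2) gives the estimate.

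The last assertion follows from Proposition \ref{prop:crit} (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:word}]
Let $(b_\delta)_{\delta\in\Gamma}$ be an equivariant continuous partition of unity, with compact supports, on the convex hull of the limit set of $\Gamma$. We put
\[\mathsf d(z,z')\defeq\sum_{\delta,\delta'}b_\delta(z)b_{\delta'}(z')\,|\delta^{-1}\delta'|.\]
This function is continuous, symmetric and $\Gamma$-invariant. By the Morse lemma it is additive along geodesics up to a bounded error. For large $T$, the function $f_T(v)\defeq\mathsf d(\phi_{-T}v,\phi_Tv)/2T$ is positive and flip invariant.

We cut a long piece of the axis of $\gamma$ into segments of length $2T$ and average over the position of the cuts. This gives $\big|\int_\gamma f_T-\|\gamma\|\big|\leqslant C\ell(\gamma)/T$, with $C$ independent of $T$ and $\gamma$. As $\ell(\gamma)/\|\gamma\|$ is bounded, the result follows from Theorem \ref{thm:univ} applied to $f_T$.
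\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bottom}]
Let $O\subset\flow$ be the union of the closed orbits of the $\gamma_i^{\pm1}$. These orbits are hyperbolic, so $O$ has a neighborhood which contains no other complete orbit. Hence there are a smaller neighborhood $U$ of $O$ and $T>0$ such that every other closed orbit spends time at least $T$ outside $U$.

We choose continuous flip invariant functions $f_0,\dots,f_k$ such that $f_0>0$ everywhere, $f_0>2R/T$ outside $U$, and
\[\int_{\gamma_j}f_0=a_j,\qquad\int_{\gamma_j}f_i=\delta_{ij}\quad\text{for }1\leqslant i,j\leqslant k.\]
Let $\varrho,u_0,\dots,u_k$ be given by Theorem \ref{thm:univ} for a small $\epsilon$. The matrix $(\alpha_{(\varrho,u_i)}(\gamma_j))_{i,j\geqslant1}$ is within $O(\epsilon)$ of the identity. So there are $c_i=O(\epsilon)$ such that $\rho\defeq(\varrho,u_0+\sum_ic_iu_i)$ satisfies $\alpha_\rho(\gamma_j)=a_j$ for all $j$.

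Moreover, $|\alpha_\rho(\gamma)-\int_\gamma f_0|=O(\epsilon)\ell(\gamma)$ uniformly in $\gamma$. For small $\epsilon$ we get $\alpha_\rho(\gamma)\geqslant\frac12\int_\gamma f_0$ for all $\gamma\neq e$. Hence $\rho$ is a Margulis spacetime by Proposition \ref{prop:crit} (1), and $\alpha_\rho(\gamma)>R$ whenever the orbit of $\gamma$ is not in $O$.
\end{proof}

\end{document}
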